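\documentclass[envcountsect,envcountsame,oribibl]{llncs}

\usepackage{amsmath,amsfonts,amssymb}

\newenvironment{proofof}[1]%
      {\par\noindent{\it Proof of #1.}}%
      {\qed \medskip}

\newcommand{\Exp}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\acrit}{\alpha_\mathrm{crit}}
\newcommand{\aloc}{\alpha_\mathrm{loc}}
\newcommand{\areg}{\alpha_\mathrm{reg}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mass}[1]{\left\langle #1 \right\rangle}
\newcommand{\Cost}{\mathrm{Cost}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Score}{\mathrm{Score}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{The Local Threshold for Independent Sets in Random Graphs from an Amortized First Moment Method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We prove that the largest independent set that a local algorithm can find in a random graph of average degree $c$ has density $(\ln c+\ln\ln c+O(1))/c$. The upper bound also holds for polynomials of degree $o(\ln n)$. The algorithm is a greedy search with swaps, and the matching bound comes from a first moment inequality whose error term we reduce repeatedly by amortizing it over correlated runs.
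\end{abstract}

\section{Introduction}

How large an independent set can we find in the random graph $G(n,c/n)$? The size of the largest one is known quite precisely. Its density converges to a constant $\acrit(c)$~\cite{bgt}, and Frieze~\cite{frieze} showed that for large $c$
\begin{equation}
\label{eq:frieze}
\acrit(c)=\frac{2}{c}\,\big(\ln c-\ln\ln c+1-\ln 2+o(1)\big) \, .
\end{equation}
Dani and Moore~\cite{dani-moore} used a weighted second moment method to locate $\acrit$ within $O(\sqrt{\ln c}/c^{3/2})$. For random regular graphs the exact value was found by Ding, Sly, and Sun~\cite{dss} for large degrees, and recently for all degrees at least $20$~\cite{twenty}.

None of these proofs finds the set. The greedy algorithm reaches density $\ln(1+c)/c$, about half of~\eqref{eq:frieze}, and the question of how far efficient algorithms can go dates back to Karp~\cite{karp}. Coja-Oghlan and Efthymiou~\cite{coja} showed that the space of independent sets shatters beyond $(1+o(1))\ln c/c$, which suggests a barrier. Our goal is to locate this barrier for local algorithms to within $O(1/c)$.

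In a \emph{local algorithm}, every vertex gets an independent random label and decides whether to join the set by applying a fixed rule to its labeled neighborhood of radius $r$. The radius may be any function of $c$, and the rule may be arbitrarily complicated. As $n\to\infty$, the density of the output tends to the probability that the rule accepts the root of a Galton--Watson tree with Poisson$(c)$ offspring. Let $\aloc(c)$ be the supremum of these densities. Define $\areg(d)$ in the same way for the $d$-regular tree, which describes random $d$-regular graphs.

Gamarnik and Sudan~\cite{gamarnik-sudan} proved that local algorithms are not optimal for large degrees. Rahman and Vir\'ag~\cite{rahman-virag} then found the leading term,
\[
\aloc(c)=(1+o(1))\,\frac{\ln c}{c} \, ,
\]
and Wein~\cite{wein}, improving on~\cite{gjw}, extended their bound to low-degree polynomials. There are many refinements of the greedy algorithm, e.g.~\cite{hoppen-wormald}, but we know of none that has been proved to gain more than $O(1/c)$.

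A rough calculation suggests that more is possible. Given an independent set of size $xn/c$, a typical vertex has Poisson$(x)$ neighbors in it. The greedy algorithm stops at $x\approx\ln c$, when the vertices with no such neighbor run out. However, a vertex with exactly one such neighbor can be swapped for it. Each swap frees an average of $cx\e^{-x}$ further vertices for swapping, namely those that had two neighbors in the set and have just lost one. Thus swaps sustain themselves, and occasionally enlarge the set, until $x\approx\ln c+\ln\ln c$. We will show that this algorithm works, and that no local algorithm beats it by more than a constant in $x$.

\begin{theorem}
\label{thm:main}
There is a constant $C$ such that, for sufficiently large $c$ and $d$,
\begin{gather*}
\frac{\ln c+\ln\ln c-7}{c}\le\aloc(c)\le\frac{\ln c+\ln\ln c+C}{c} \, ,\\
\frac{\ln d+\ln\ln d-8}{d}\le\areg(d)\le\frac{\ln d+\ln\ln d+C}{d} \, .
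\end{gather*}
\end{theorem}

\noindent
The hard-core model on the $d$-regular tree has its reconstruction threshold, which physicists identify with the onset of clustering, at density $(\ln d+\ln\ln d+O(\ln\ln\ln d))/d$~\cite{brightwell-winkler,bst}. Thus the local barrier and the reconstruction threshold agree in their second term as well as their first.

The upper bound applies to many algorithms that see the whole graph. Let $f$ map graphs on $n$ vertices to $[0,1]^n$, possibly using a random seed. If we select each $v$ with probability $f_v$ and then remove one end of every selected edge, we get an independent set of expected size at least
\[
\val(f)=\sum_v f_v-\sum_{uv\in E}f_uf_v \, .
\]
If $f$ is the indicator of an independent set, $\val(f)$ is its size. The \emph{total influence} of $f$ is $\Inf(f)=\sum_e\Exp\,\|f(G)-f(G^e)\|^2$, where $G=G(n,c/n)$ and $G^e$ is $G$ with the pair $e$ resampled.

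\begin{theorem}
\label{thm:stable}
For any fixed $c>0$, if $\Inf(f)=o(n\ln n)$ then
\[
\Exp\,\val(f)\le\big(\aloc(c)+o(1)\big)\,n \, .
\]
In particular, this holds if $f$ is obtained by truncating to $[0,1]^n$ a polynomial map $p$ of degree $o(\ln n)$ in the edge indicators with $\Exp\|p\|^2=O(n)$.
\end{theorem}

\noindent
This is a smaller range of degrees than in~\cite{wein}, but there is no loss in the density. We do not determine the constant term in Theorem~\ref{thm:main}, and we prove nothing about general polynomial-time algorithms.

Theorem~\ref{thm:main} also tells us how far local algorithms are from being exactly half-optimal. In addition, it improves the bound $(\ln d+O(1))/d$ of Shearer~\cite{shearer} and Lauer and Wormald~\cite{lauer-wormald} for arbitrary graphs of large girth.

\begin{corollary}
\label{cor:main}
As $c\to\infty$,
\[
\frac{\aloc(c)}{\acrit(c)}=\frac12+\frac{\ln\ln c+O(1)}{\ln c} \, .
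\]
For each sufficiently large $d$, every graph with $n$ vertices, maximum degree at most $d$, and sufficiently large girth has an independent set of size at least $(\ln d+\ln\ln d-8)\,n/d$.
\end{corollary}

\section{The amortized first moment method}

We prove the upper bound on the $d$-regular tree, with $d$ large. Write $L=\ln d$, and let $o$ and $o'$ be adjacent vertices. A \emph{factor} is a family $f=(f_v)$ computed from i.i.d.\ labels by a measurable, isomorphism-invariant rule of finite radius. One real label can encode countably many, so we may add labels whenever we like. The \emph{mass} of a factor $f$, or of a factor set $A$, is
\[
\mass{f}=d\,\Exp f_o \, ,\qquad |A|=\mass{\one_A} \, .
\]
In other words, we count vertices in units of $n/d$.

The first moment method in random regular graphs shows that every factor $Y$ with finitely many values satisfies the entropy inequality
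\[
\frac d2\,H(Y_o,Y_{o'})\ge(d-1)\,H(Y_o) \, ;
\]
see~\cite{backhausz-szegedy,bgh}. Equivalently, the mutual information of $Y_o$ and $Y_{o'}$ is at most $(2/d)H(Y_o)$. For any function $g\ge0$ of two values, this information is at least $\Exp\ln g(Y_o,Y_{o'})+\Exp[1-g(Y_o,\tilde Y_o)]$, where $\tilde Y$ is an independent copy of $Y$. For an independent set of mass $x\ge\e$, taking $g(i,j)=1-ij$ gives $x^2/2\le x\ln(\e d/x)$, so $x\le2L$.

More generally, let $m_i$ be the mass of the value $i$, and let $\gamma(i,j)\in[0,1]$ satisfy
\begin{equation}
\label{eq:oneway}
\gamma(i,j)\,\gamma(j,i)=0\quad\text{for all $i,j$} \, .
\end{equation}
Taking $g(i,j)=(1-\gamma(i,j))(1-\gamma(j,i))$ gives
\begin{equation}
\label{eq:first}
\sum_i m_i\sigma_i\le d\,H(Y_o)+\Cost \, ,
\end{equation}
where
\[
\sigma_i=\sum_j m_j\gamma(i,j)
\quad\text{and}\quad
\Cost=d^2\,\Exp\ln\frac{1}{1-\gamma(Y_o,Y_{o'})} \, .
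\]
We call $\gamma(i,\cdot)$ the \emph{shield} of a vertex with value $i$. It describes a set of mass $\sigma_i$ that the vertex claims to avoid, and $\Cost$ is the penalty for the edges that violate these claims. Condition~\eqref{eq:oneway} says that no pair is claimed twice.

Let $x^\star=d\,\areg(d)$, and fix a factor independent set $I$ of mass $x\ge x^\star-1/d$. Our goal is to bound
\[
\kappa_0=x-L-\ln(2L)
\]
by a constant, so we assume that $\kappa_0\ge1$.

Applying~\eqref{eq:first} to $I$ alone is useless here, since it holds with about $L^2/2$ to spare. Rahman and Vir\'ag~\cite{rahman-virag} and Wein~\cite{wein} spread this surplus over many correlated runs of the algorithm. But each run must then specify which of the vertices from earlier runs it uses, and this can take entropy of order $L$. To reach a constant error, we have to show that the algorithm cannot keep many such choices open.

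To do this we reveal the labels gradually. Brownian labels were used for factors on trees by Nam, Sly, and Zhang~\cite{nsz}, and trees of correlated runs were used for spin glasses by Huang and Sellke~\cite{huang-sellke}. A \emph{path} $\omega=(\omega_v)$ is a family of independent Brownian motions on $[0,1]$, and $I(\omega)$ is the output of the algorithm on the labels $\omega_v(1)$. Define
\[
q_v(t)=\Pr\big[v\in I(\omega)\;\big|\;\omega[0,t]\big] \, ,\qquad
V(t)=\mass{q(t)\,(1-q(t))} \, .
\]
Each $q_v$ is a continuous martingale that starts at $x/d$ and ends at $0$ or $1$, and $q_u+q_v\le1$ on every edge. The function $V$ is nonincreasing. If two paths agree up to time $t$ and then continue independently, their outputs satisfy $|I\setminus I'|=V(t)$.

We work at a \emph{scale} $a$, where $2\le a\le40L$. The part of $I$ that is still very uncertain at this scale has mass
\[
y_a(t)=\mass{q(t)\,\one[q(t)<a^{-4}]} \, .
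\]
For $0<t<1$, $q_o(t)$ is a real-analytic function of finitely many Gaussians, and its mean is $x/d<a^{-4}$. Hence
\begin{equation}
\label{eq:noatom}
\Pr[q_o(t)=a^{-4}]=0\quad\text{for every $t\in[0,1]$} \, .
\end{equation}
It follows that $y_a$ is continuous, with $y_a(0)=x$ and $y_a(1)=0$.

Next we describe the structures to which we apply~\eqref{eq:first}. A \emph{nested pair} is a pair of factor sets $A\subseteq B$ such that no edge joins a vertex of $A$ to a vertex of $B$. A \emph{test} consists of a finite-valued factor $Y$ of a path $\omega$ and some further labels, and a function $\gamma$ satisfying~\eqref{eq:oneway}, with the following properties.
\begin{itemize}
\item The value $Y_v$ determines whether $v$ lies in the \emph{reference set} $R=I(\omega)$, and whether it lies in each set of a nested pair $(X^-,X^+)$ with $X^-\subseteq R\subseteq X^+$. We write $P=X^+\setminus R$ and $U=R\setminus X^-$.
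\item $Y$ is constant on $X^-$ and constant outside $X^+$. Its other values, which it takes on $P\cup U$, are called \emph{marks}.
\item Only vertices of $P$ have nonzero shields. Each of their shields is $1$ on $X^-$ and $0$ outside $X^+$.
\end{itemize}
We think of $P$ as vertices that might enter the reference set, and of $U$ as those that might leave it. A test is an \emph{$a$-test, based at time $t$}, if $V(t)\le a$ and the following three conditions hold.
\begin{description}
\item[\rm(T1)] $|P|+|U|\le a^6$.
\item[\rm(T2)] $\mass{\one_R\,(1-\gamma(i,Y))}\le2a$ for each mark $i$ of $P$.
\item[\rm(T3)] If $(A,B)$ is a nested pair computed from $\omega[0,t]$ and from labels independent of all those used by the test, then
\[
|A\cap X^-|+|B\cup X^+|\ge|A|+|B|-a^6/d \, .
\]
\end{description}
In (T3) we may take $A=B$ to be the output on an independent continuation of $\omega[0,t]$. Then $|B\cup X^+|\le|X^+|+V(t)$, so every $a$-test satisfies
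\begin{equation}
\label{eq:balance}
|P|-|U|\ge-a-1 \, .
\end{equation}

Let $\eta(m)=m\ln(\e/m)$, which is at most $1$. Let $\Ent$ be the sum of $\eta(m_i)$ over all marks, and let $b_a=\min(a,\ln(2L))$. The score of a test is
\[
\Score_{a,\kappa}=\sum_{\text{marks $i$ of $P$}}\!\! m_i\min(\kappa+\sigma_i-x,\;a)\;+\;b_a\big(|P|-|U|\big)-\Cost-\Ent \, .
\]
Why is this the right quantity? Naming a vertex of $P$ takes entropy $L$, naming a vertex of $U$ inside $R$ takes at most $\ln(2L)$, and a shield that covers $R$ earns $x$. Thus each exchange of one vertex for another makes a profit of $\kappa_0$ in~\eqref{eq:first}. The score is the total profit, capped at $a$ per vertex so that we can pass from one scale to the next.

For $\kappa\ge0$, we say that $\cP(a,\kappa)$ holds if
\begin{description}
\item[\rm(P1)] there is a time $t$ with $y_a(t)=a/20$ and $V(t)\le a$, and
\item[\rm(P2)] every $a$-test has $\Score_{a,\kappa}\le a^3$.
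\end{description}
We will show that $\cP$ holds at a scale of order $L$, and that $\cP$ at scale $a$ implies both $\kappa=O(\ln^2a)$ and $\cP$ at a scale of order $\ln^2a$.

\section{Reaching and bounding the threshold}

We begin with the algorithm. Here we work on the Poisson tree, where the mass of a set is $c$ times its density. The labels divide the vertices independently into pools, and each phase of swaps uses a new pool.

\begin{lemma}
\label{lem:phase}
Let $I_0$ be an independent set of mass $x_0\ge10$, computed locally from the forest induced by the old pools. Suppose each vertex lies in the new pool with probability
\[
\rho=\frac{9\,\e^{x_0}}{c\,x_0} \, .
\]
Then there is an independent set of mass at least $x_0+1/25$, computed locally from the forest induced by the old and new pools.
\end{lemma}

\noindent
The next lemma carries lower bounds to the regular tree, and upper bounds back to the Poisson tree.

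\begin{lemma}
\label{lem:transfer}
If $d=\lfloor c-c^{2/3}\rfloor$, then $\aloc(c)\le\areg(d)+o(1/c)$ as $c\to\infty$.
\end{lemma}

We now return to the regular tree and the set $I$. The upper bound rests on two facts about $I$. The first uses its locality: a vertex that has become a serious candidate cannot have many neighbors that are also candidates.

\begin{lemma}
\label{lem:ito}
Let $K\ge3$ and $t<1$. Let $\tau_v$ be the first time in $[t,1]$ at which $q_v\ge1/K$, or $\infty$ if there is none, and let $\tau=\max(\tau_o,\tau_{o'})$. Then
\[
d^2\,\Exp\big[q_o(\tau)\,q_{o'}(\tau);\ \tau<\infty\big]\le20\,V(t)\ln K \, .
\]
\end{lemma}

\noindent
The second uses its near-optimality: essentially no more vertices can leave than enter.

\begin{lemma}
\label{lem:exchange}
Let $(A,B)$ be a nested pair.
\begin{description}
\item[\rm(a)] If $J$ is any factor independent set of mass $x$, then
\[
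|A\cap J|+|B\cup J|\ge|A|+|B|-1/d \, .
\]
\item[\rm(b)] Suppose $(A,B)$ is computed from $\omega[0,t]$ and from labels independent of $\omega$. For $K\ge3$, let $J^-$ be the set of vertices with $q>1-1/K$ throughout $[t,1]$, and let $J^+$ be the set with $q\ge1/K$ at some time in $[t,1]$. Then
\[
|A\cap J^-|+|B\cup J^+|\ge|A|+|B|-K/d \, .
\]
\end{description}
\end{lemma}

\noindent
The induction starts with the ordinary first moment bound.

\begin{lemma}
\label{lem:base}
$\cP(20x,\kappa_0)$ holds.
\end{lemma}

\noindent
Below, $a_0$ is a sufficiently large absolute constant. At a fixed scale, $V$ has to fall as fast as $y_a$ does.

\begin{lemma}
\label{lem:halve}
Suppose that $\cP(a,\kappa)$ holds, that $a\ge a_0$, and that $10^5\ln^2a\le y\le a/20$. If $y_a(t)=y$ and $V(t)\le20y$, then at some later time $t''$
\[
y_a(t'')=y/2\quad\text{and}\quad\kappa+V(t'')<10y \, .
\]
\end{lemma}

\noindent
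Once $V$ is small, further runs of the algorithm are cheap to describe, and we can amortize the error $a^3$ over them.

\begin{lemma}
\label{lem:amortize}
Suppose that $\cP(a,\kappa)$ holds and that $a\ge a_0$. Let $a'$ be the number of the form $2^{-k}a$ with
\[
2\cdot10^6\ln^2a\le a'<4\cdot10^6\ln^2a \, .
\]
Let $\kappa'=\kappa$ if $a'\le\ln(2L)$, and $\kappa'=\kappa-1$ otherwise. Then $\kappa<a'$, and if $\kappa'\ge0$ then $\cP(a',\kappa')$ holds.
\end{lemma}

\section{Proofs}

\begin{proofof}{Lemma~\ref{lem:phase}}
The phase has rounds $r=0,\ldots,\lfloor x_0\rfloor-1$. Before round $r$ our independent set is $Z_r\cup W_r$, where $Z_r\subseteq I_0$ and $W_r$ lies in the new pool. Initially $Z_0=I_0$ and $W_0=\emptyset$.

A new vertex is \emph{due} in the first round $r$ in which it has at most one neighbor in $Z_r$. It is \emph{eligible} in that round if it has exactly one neighbor in $Z_r$ and none in $W_r$. Each eligible vertex is \emph{chosen} with a probability $p_r$. A chosen vertex with no chosen neighbor enters $W$, and its neighbor in $Z$ leaves $Z$. This rule is local and keeps the set independent.

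Let $z_r$, $w_r$, and $\chi_r$ be the masses of $Z_r$, of $W_r$, and of the vertices chosen in round $r$. Let $\beta_0=1$, and let $\beta_r=1-\e^{-(z_{r-1}-z_r)}$ for $r\ge1$.

First suppose that the root is new. It has no effect on other vertices until it is chosen, so we can find its fate by running the algorithm separately on the subtrees of its children. These are independent Poisson trees. In these runs, the numbers of children in $Z_r$, in $Z_{r-1}\setminus Z_r$, in $W_r$, and chosen in round $r$ are independent Poisson variables, whose means are the corresponding masses. The eligible vertices therefore have mass
\begin{equation}
\label{eq:eligible}
\rho c\,z_r\,\e^{-z_r-w_r}\beta_r \, .
\end{equation}
If this is at least $1$, we set $p_r$ so that $\chi_r=1$. Then $w_{r+1}=w_r+1/\e$.

Now suppose that the root is in $I_0$. This event is independent of its new children and their subtrees. While the root remains in $Z$, such a child enters in round $r$ exactly when it has no child in $Z_r\cup W_r$, it has a child in $Z_{r-1}$ if $r\ge1$, its coin succeeds, and it has no chosen child. For different $r$ these conditions are disjoint. So the numbers of children meeting them are independent Poisson variables, with means $\rho c\,\e^{-z_r-w_r}\beta_rp_r/\e=1/(\e z_r)$. Hence
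\[
z_{r+1}=z_r\,\e^{-1/(\e z_r)} \, .
\]

In particular $z_r\ge x_0-r/\e\ge x_0/2$. The gain in round $r$ is $1/\e-(z_r-z_{r+1})$, which lies between $1/(3\e^2z_r)$ and $1/(2\e^2z_r)$. Thus $z_r-z_{r+1}\ge1/3$, and the total gain never exceeds $1/7$. By induction, \eqref{eq:eligible} is always at least $(9/2)\,\e^{-1/7}(1-\e^{-1/3})>1$, as required. The total gain is at least $\lfloor x_0\rfloor/(3\e^2x_0)\ge1/25$.
\end{proofof}

\begin{proofof}{Lemma~\ref{lem:transfer}}
Let $D$ be Poisson with mean $c$, so that $\Pr[D<d]\le\e^{-c^{1/3}/2}$. In the Poisson tree, let each vertex of degree at least $d$ pick $d$ of its edges at random, and keep the edges picked by both ends. For $k\ge d$, a child has degree $k$ and picks the edge to its parent with probability
\[
\Pr[D=k-1]\,\frac dk=\frac dc\,\Pr[D=k] \, .
\]
Condition on the root having degree at least $d$. Its cluster of kept edges is then a cluster of bond percolation on the $d$-regular tree, with parameter $p=(d/c)\Pr[D\ge d]$. Given this cluster, the rest of the tree consists of independent pieces hanging from its vertices. The law of each piece depends only on the number of kept edges at its vertex.

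We can therefore simulate a Poisson algorithm of density $\alpha$ on the regular tree. We percolate, let each vertex generate its hanging piece from its label, and run the algorithm on each cluster. (To get independent edge labels on a tree, add uniform labels at the two ends mod $1$.) The output has density $\alpha+o(1/c)$, which is $O(\ln c/c)$ since $\alpha\le\acrit$.

Only a closed edge can have both ends in the output. The number $Z$ of closed edges at $o$ is binomial with mean $\mathrm{\Theta}(c^{2/3})$. Given that $oo'$ is closed, its ends are accepted independently, each with probability
\[
\frac{\Exp[Z;\ \text{$o$ accepted}]}{\Exp Z}\le2\Pr[\text{$o$ accepted}]+d\Pr[Z>2\,\Exp Z]=O(\ln c/c) \, .
\]
Removing both ends of all such edges costs $O(c^{2/3}\ln^2c/c^2)=o(1/c)$.
\end{proofof}

\begin{proofof}{Lemma~\ref{lem:ito}}
Write $\mathrm{d}q_v=\sum_z\xi_{vz}\,\mathrm{d}\omega_z$, where the sum is finite. Note that $q_v>0$ before time $1$. Let $\phi(q)=-q\ln q$. Since $\phi''=-1/q$ and $\phi(q_o(1))=0$, It\^o's formula gives
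\begin{equation}
\label{eq:ito-vertex}
\Exp\big[\phi(q_o(\tau_o));\ \tau_o<\infty\big]=\frac12\,\Exp\int_{\tau_o\wedge1}^1\sum_z\frac{\xi_{oz}^2}{q_o}\,\mathrm{d}r \, .
\end{equation}
Similarly, $g(p,q)=pq(1+p+q)/5$ vanishes at $(q_o(1),q_{o'}(1))$. Writing $\nabla^2g$ for its Hessian form at $(q_o,q_{o'})$, we have
\begin{equation}
\label{eq:ito-edge}
\Exp\big[g(q_o(\tau),q_{o'}(\tau));\ \tau<\infty\big]=-\frac12\,\Exp\int_{\tau\wedge1}^1\sum_z\nabla^2g\,[\xi_{oz},\xi_{o'z}]\,\mathrm{d}r \, .
\end{equation}
For $p+q\le1$ we have $g_{pp}=2q/5$, $g_{qq}\ge0$, and $0\le g_{pq}\le3/5$. Thus $g_{pp}\,(g_{qq}+1/q)\ge g_{pq}^2$, and likewise with $p$ and $q$ exchanged. This means that
\[
-\nabla^2g\,[\xi_{oz},\xi_{o'z}]\le\xi_{vz}^2/q_v\quad\text{for both $v=o$ and $v=o'$} \, .
\]
For each $z$ we use the endpoint $v$ farther from $z$. By symmetry the two endpoints contribute equally, so~\eqref{eq:ito-edge} is at most $\Exp\int_{\tau_o\wedge1}^1\sum_z\xi_{oz}^2/q_o\,\mathrm{d}r$, with the sum restricted to those $z$ that are closer to $o'$ than to $o$. Each $z\ne o$ has this property for exactly one neighbor $o'$. Summing over the $d$ neighbors, and using~\eqref{eq:ito-vertex} and $g\ge pq/5$, gives
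\[
d^2\,\Exp\big[q_o(\tau)\,q_{o'}(\tau);\ \tau<\infty\big]\le10\,d\,\Exp\big[\phi(q_o(\tau_o));\ \tau_o<\infty\big] \, .
\]
Given $q_o(t)=q$, the last expectation is $\phi(q)$ if $q\ge1/K$, and $Kq\,\phi(1/K)=q\ln K$ otherwise. In both cases it is at most $2q(1-q)\ln K$.
\end{proofof}

\begin{proofof}{Lemma~\ref{lem:exchange}}
For (a), the set $A\cup(J\cap B)$ is independent. Its mass $x+|A\setminus J|-|J\setminus B|$ is therefore at most $x^\star\le x+1/d$, which is the claim.

For (b), write $q=q(t)$, and for $\lambda>0$ let
\[
A_\lambda=\{u\in A:1-q_u<\lambda\} \, ,\qquad W_\lambda=\{w\notin B:q_w<\lambda\} \, .
\]
Every neighbor of $A_\lambda$ lies in $W_\lambda$, so $(I(\omega)\setminus W_\lambda)\cup A_\lambda$ is independent. Comparing its mass with $x^\star$ gives
\[
\mass{(1-q)\one_{A_\lambda}}\le\mass{q\one_{W_\lambda}}+1/d \, .
\]
Integrating against $\lambda^{-2}\,\mathrm{d}\lambda$ over $\lambda>1/K$, we get
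\[
\mass{\one_A\min(1,K(1-q))}\le\mass{(1-\one_B)\min(1,Kq)}+K/d \, .
\]
A continuous martingale that starts at $p$ and ends in $\{0,1\}$ reaches $[1/K,1]$ with probability $\min(1,Kp)$. So the last inequality says that $|A\setminus J^-|\le|J^+\setminus B|+K/d$.
\end{proofof}

We will use two elementary bounds on entropy. Suppose a set of mass $M$ is split into parts of masses $\mu_1,\mu_2,\ldots$ and a remainder of mass $\mu_0$. Then
\begin{equation}
\label{eq:parts}
\sum_{k\ge0}\mu_k\ln\frac{M}{\mu_k}\le\sum_{k\ge1}\big(\eta(\mu_k)+\mu_k\ln M\big) \, .
\end{equation}
Also, the binary entropy of $p$ is at most $p\ln\nu+1/\nu$ for any $\nu>0$. So if $\mu=\mu_1+\mu_2$, then
\begin{equation}
\label{eq:split}
\eta(\mu_1)+\eta(\mu_2)\le\eta(\mu)+\mu_2\ln\nu+\mu/\nu \, .
\end{equation}

\begin{proofof}{Lemma~\ref{lem:base}}
Let $a=20x\le40L$. Then (P1) holds with $t=0$, and $b_a=\ln(2L)\ge\ln x$. For any test, revealing first $\one_R$ and then the marks, \eqref{eq:parts} gives
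\[
d\,H(Y_o)\le xL+1+L\,|P|+b_a|U|+\Ent \, .
\]
Since $\kappa_0-x=-L-b_a$, inequality~\eqref{eq:first} now shows that
\[
\Score_{a,\kappa_0}\le\sum_im_i\sigma_i-L\,|P|-b_a|U|-\Cost-\Ent\le xL+1\le a^3 \, .
\]
\end{proofof}

\begin{proofof}{Lemma~\ref{lem:halve}}
Let $K=a^4$, define $\tau_v$ as in Lemma~\ref{lem:ito}, and let $M=\{v:\tau_v=t\}$. By optional stopping, the vertices with $t<\tau_v<\infty$ have mass $Ky$. By~\eqref{eq:noatom}, there is a time $t'$ such that those with $t<\tau_v\le t'$ have mass $Ky/2$. Optional stopping also gives $y_a(t')\ge y/2$, so $y_a(t'')=y/2$ for some $t''\ge t'$. Since $V$ is nonincreasing, it suffices to derive a contradiction from
\begin{equation}
\label{eq:suppose}
\kappa+V(t')\ge10y \, .
\end{equation}

We build a test based at $t$. Let $R=I(\omega)$, and let $R'$ be the output on an independent continuation of $\omega[0,t']$. With $J^\pm$ as in Lemma~\ref{lem:exchange}, set
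\[
X^-=J^-\cap R' \, ,\qquad X^+=J^+\cup R' \, .
\]
This is a nested pair, and $X^-\subseteq R\cap R'\cap M$. We give three kinds of shields to the vertices $w\in P$.
\begin{itemize}
\item If $w\in R'$, its shield is the indicator of $R\cap R'$.
\item If $w\notin R'$ and $\tau_w\le t'$, we call $w$ \emph{early}. Its shield is $1$ on $X^-$, $1-K^{-2}$ on the rest of $(R\cup R')\cap M$, and $0$ elsewhere.
\item Otherwise $w$ is \emph{late}. Its shield is $1$ on $X^-$, $1-K^{-2}$ on the rest of $R\cap M$, and $0$ elsewhere.
\end{itemize}
The only vertices of $P$ covered by any shield are those in $R'$, and their own shields vanish on $P$. So~\eqref{eq:oneway} holds. The value $Y_v$ records membership in $X^-$, $X^+$, $R$, $R'$, $M$, and $\{\tau_v\le t'\}$, so $\Ent\le64$.

Given $q_v(t)=q$, the vertex $v$ lies in $J^+\setminus R$ with probability at most $\min(Kq,1-q)\le2Kq(1-q)$. The same bound holds for $R\setminus J^-$. Hence
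\[
|P|+|U|\le(4K+2)\,V(t)\le6Ka \, ,
\]
which gives (T1). It also shows that the factor $1-K^{-2}$ reduces the mass of a shield by at most $1$. Since $|R\setminus M|=|R'\setminus M|=y$ and $|R\setminus R'|\le a$, we have (T2). Lemma~\ref{lem:exchange}(b) followed by Lemma~\ref{lem:exchange}(a) gives (T3). Thus we have an $a$-test.

The early vertices have mass at least $Ky/2-y\ge Ky/3$. Since $|R\cup R'|=x+V(t')$, their shields have mass $\sigma\ge x+V(t')-2y-1$. By~\eqref{eq:suppose}, $\min(\kappa+\sigma-x,a)\ge7y$ for each of them. The late vertices have mass at most $Ky/2$, and for them $\sigma-x\ge-2y$. The vertices of $R'\setminus R$ have mass at most $a$, and for them $\sigma-x\ge-a$. So the first term of the score is at least $(4/3)Ky^2-a^2$.

Only early and late vertices incur any cost, and they pay $2\ln K$ for each neighbor under their shield. Given the path up to time $\tau_w$, a neighbor $u$ of $w$ lies in $R$ with probability $q_u(\tau_w)$. If $\tau_w\le t'$, the same is true of $R'$. Moreover, $q_w(\tau_w)\ge1/K$, and $\tau_u\le\tau_w$ whenever $u\in M$. Lemma~\ref{lem:ito} therefore gives
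\begin{align*}
\Cost&\le4\ln K\cdot d^2\,\Exp\big[q_{o'}(\tau_o);\ \tau_o<\infty,\ o'\in M\big]\\
&\le80\,K\,V(t)\ln^2K\le25600\,Ky\ln^2a\le Ky^2/3 \, .
\end{align*}
Combining these bounds with~\eqref{eq:balance}, we get
\[
\Score_{a,\kappa}\ge Ky^2-a^2-a(a+1)-64>a^3 \, ,
\]
which contradicts (P2).
\end{proofof}

\begin{proofof}{Lemma~\ref{lem:amortize}}
We take $a_0$ large enough that $512a'+a'^6\le a/2$. Starting from (P1) and applying Lemma~\ref{lem:halve} repeatedly, we find times $s<s'$ with
\[
y_a(s)=\frac{256a'}{20} \, ,\quad V(s)\le256a' \, ,\qquad
y_a(s')=\frac{a'}{20} \, ,\quad\kappa+V(s')<a' \, .
\]
In particular $\kappa<a'$. Since $y_{a'}\ge y_a$, we have $y_{a'}=a'/20$ at some time in $[s',1]$. This proves (P1) at scale $a'$.

For (P2), let $T'$ be an $a'$-test. We denote its ingredients with primes, and write $b'=b_{a'}$ and $V=V(s)$. The constants in $O(\cdot)$ below are absolute. Since $V\ge y_a(s)/2>a'$, the test $T'$ is based at a time later than $s$.

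\smallskip\noindent\emph{The combined test.}
Take $N=\lceil a^3\rceil$ copies $T_1,\ldots,T_N$ of $T'$. Their paths agree with a path $\omega$ on $[0,s]$, and otherwise they are independent of $\omega$ and of each other. Let $R=I(\omega)$, so that $|R\setminus R_j|=|R_j\setminus R|=V$. We define a test $T$ by
\[
Y=(\one_R,Y_1,\ldots,Y_N) \, ,\qquad X^-=R\cap\bigcap_jX_j^- \, ,\qquad X^+=R\cup\bigcup_jX_j^+ \, .
\]
Say that $T_j$ \emph{touches} the vertices of $(R\mathbin{\triangle}R_j)\cup P_j\cup U_j$. These have mass at most $2V+a'^6\le a/2$. The set $P\cup U$ consists of all touched vertices, so $|P|+|U|\le a^4$ and (T1) holds.

Lemma~\ref{lem:exchange}(a) for $R$, followed by (T3) for each $T_j$ in turn, gives (T3) for $T$ at time $s$. If instead we start from the pair $(R,R)$ and apply (T3) for each $T_j$, we get $|P|-|U|\ge-a^6/d$. Since $b'\le b_a\le a\le40L$, it follows that
\begin{equation}
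\label{eq:multiplier}
b_a\big(|P|-|U|\big)\ge b'\big(|P|-|U|\big)-1 \, .
\end{equation}

Let $D_j$ be the set touched by $T_1,\ldots,T_{j-1}$, and define
\[
p_j=|P_j\cap D_j| \, ,\qquad u_j=|U_j\cap D_j| \, ,\qquad F_j=R_j\setminus(R\cup D_j) \, .
\]
Given $\omega[0,s]$, the set $R_j$ is independent of $R$ and $D_j$. Its vertices with $q(s)<a^{-4}$ have mass $y_a(s)$. Of this mass, at most $a^{-4}|D_j|\le1$ lies in $D_j$, and at most $a^{-4}y_a(s)\le1$ lies in $R$. Thus
\begin{equation}
\label{eq:fresh}
6a'\le|F_j|\le V \, .
\end{equation}

\smallskip\noindent\emph{Its shields.}
A vertex of $P$ that is first touched by $T_j$ lies either in $P_j\setminus(R\cup D_j)$ or in $F_j$. In the first case it keeps its shield from $T_j$. A vertex $v\in F_j$ gets the shield that is $1$ on $R\cap R_j$, is $\gamma'(Y_j(w),Y_j(v))$ at each $w\in P_j\cap D_j$, and is $0$ elsewhere. In other words, when $w$ has been seen before, its claims against $F_j$ are reversed and credited to $F_j$.

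All these shields are $1$ on $X^-$ and $0$ outside $X^+$. A shield assigned at step $j$ vanishes on the vertices of $P$ first touched later, and the shields of $F_j$ also vanish on those first touched at step $j$. So~\eqref{eq:oneway} for $T$ follows from~\eqref{eq:oneway} for $T'$. Each shield misses at most $2a'+V\le2a$ of $R$, giving (T2). Hence $T$ is an $a$-test. There are no edges between $F_j$ and $R\cap R_j$, and all the other claims come from distinct claims of the $T_j$. Therefore
\begin{equation}
\label{eq:cost}
\Cost\le N\,\Cost' \, .
\end{equation}

We now bound the contribution of step $j$ to each remaining term of the score. Let $S'$ denote the first term of $\Score_{a',\kappa'}(T')$. For any $\sigma$,
\[
\min(\kappa+\sigma-x,a)\ge\min(\kappa'+\sigma-x,a')+(\kappa-\kappa') \, .
\]
The set $P_j\cap(R\cup D_j)$ has mass at most $p_j+V$. So the rest of $P_j$ contributes at least
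\[
S'+(\kappa-\kappa')|P'|-(a'+1)(p_j+V)
\]
to the first term. For a vertex of $F_j$ we have $\sigma=x-V+h$, where $h\le|P'|\le a$ is the mass of its reversed claims. Hence $\min(\kappa+\sigma-x,a)\ge h-V$. By (T2) for $T'$ and~\eqref{eq:fresh}, $\mass{h\one_{F_j}}\ge p_j(|F_j|-2a')\ge4a'p_j$. Altogether, step $j$ adds at least
\begin{equation}
\label{eq:step-credit}
S'+(\kappa-\kappa')|P'|+2a'p_j-O(a'^2)
\end{equation}
to the first term.

Step $j$ adds mass at least $|P'|-p_j-V$ to $P$, and at most $|U'|-u_j+V$ to $U$. So it adds at least
\begin{equation}
\label{eq:step-balance}
b'\big(|P'|-|U'|\big)-a'p_j+b'u_j-O(a'^2)
\end{equation}
to $b'(|P|-|U|)$.

\smallskip\noindent\emph{Its entropy.}
Partition the vertices touched by $T_j$ into \emph{classes} according to $(\one_R,Y_j)$. There are at most two classes outside $P_j\cup U_j$. The others arise by splitting each mark of $T_j$ into its parts inside and outside $R\mathbin{\triangle}R_j$. By~\eqref{eq:split} with $\nu=a$, the masses $\mu$ of the classes satisfy
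\begin{equation}
\label{eq:classes}
\sum\eta(\mu)\le\Ent'+2V\ln a+3=\Ent'+O(a'^2) \, .
\end{equation}

Appending $Y_j$ to $(\one_R,Y_1,\ldots,Y_{j-1})$ creates new marks outside $D_j$, and refines the old marks inside $D_j$. Since conditioning reduces entropy, the refinement adds no more to $\Ent$ than it would if $D_j\cap R$ and $D_j\setminus R$ were each a single mark. Consider a class of mass $\mu$, of which $\mu_2$ lies in $D_j$. If it lies in $R$, let $M=|D_j\cap R|$ and $\beta=b'$. Otherwise, let $M=|D_j\setminus R|$ and $\beta=a'$. By~\eqref{eq:parts}, and by~\eqref{eq:split} with $\nu=\e^\beta/M$, this class adds at most
\[
\eta(\mu-\mu_2)+\eta(\mu_2)+\mu_2\ln M\le\eta(\mu)+\beta\mu_2+\mu M\e^{-\beta} \, .
\]
(If $M=0$, it simply adds $\eta(\mu)$.)

The terms $\beta\mu_2$ sum to at most $b'(u_j+V)+a'(p_j+V)$. The terms $\mu M\e^{-\beta}$ with $\beta=a'$ sum to at most $a^5\e^{-a'}\le1$. This covers all classes unless $a'>\ln(2L)$. In that case $\kappa-\kappa'=1$, and the classes in $R$ have $M\le x\le2L=\e^\beta$. By~\eqref{eq:balance}, their terms $\mu M\e^{-\beta}$ then sum to at most $|U'|+V\le|P'|+O(a')$. In either case, using~\eqref{eq:classes}, step $j$ increases $\Ent$ by at most
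\begin{equation}
\label{eq:step-entropy}
\Ent'+b'u_j+a'p_j+(\kappa-\kappa')|P'|+O(a'^2) \, .
\end{equation}

\smallskip\noindent\emph{Its score.}
When we add~\eqref{eq:step-credit} and~\eqref{eq:step-balance} and subtract~\eqref{eq:step-entropy}, the terms in $p_j$, $u_j$, and $\kappa-\kappa'$ cancel. Summing over $j$, and using~\eqref{eq:multiplier}, \eqref{eq:cost}, and (P2) at scale $a$, we obtain
\[
a^3\ge\Score_{a,\kappa}(T)\ge N\big(\Score_{a',\kappa'}(T')-O(a'^2)\big)-1 \, .
\]
Since $N\ge a^3$, the score of $T'$ is at most $O(a'^2)$. This is at most $a'^3$ if $a_0$ is large enough.
\end{proofof}

\begin{proofof}{Theorem~\ref{thm:main}}
For the upper bound on $\areg$, start from Lemma~\ref{lem:base} and apply Lemma~\ref{lem:amortize} until the scale falls below $a_0$. The first application produces a scale $O(\ln^2L)$. The second, if there is one, produces a scale $O((\ln\ln L)^2)$, which is less than $\ln(2L)$ for large $d$. So only the first application can reduce $\kappa$, and $\kappa\ge\kappa_0-1\ge0$ throughout. The last application gives $\kappa_0-1<a_0$. Hence $x^\star\le L+\ln L+O(1)$.

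For the lower bound on $\aloc$, put each vertex in the first pool with probability $1/2$, and run the random greedy algorithm on that pool. This gives a set of mass $\ln(1+c/2)$, and each decision almost surely depends on a finite neighborhood; see e.g.~\cite{greedy}. Discarding the vertices whose decisions need a very large radius leaves a local set of mass at least $(\ln c)/2$.

Now apply Lemma~\ref{lem:phase} as long as the mass is below $\ln c+\ln\ln c-7$. A phase starting at mass $x_0$ uses a pool of probability at most $18\,\e^{x_0}/(c\ln c)$, and successive values of $x_0$ differ by at least $1/25$. So the pools have total probability at most
\[
\frac{18\,\e^{-7}}{1-\e^{-1/25}}<\frac12 \, ,
\]
and there is room for all of them.

The remaining two bounds follow from Lemma~\ref{lem:transfer}, since replacing $c$ by $d=\lfloor c-c^{2/3}\rfloor$ changes $(\ln c+\ln\ln c)/c$ by $o(1/c)$.
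\end{proofof}

\begin{proofof}{Theorem~\ref{thm:stable}}
We replace the distant part of the graph by a fixed dummy graph, an idea used for query algorithms in~\cite{goos}. Let $B_r(v)$ be the set of vertices within distance $r$ of $v$ in $G$. Say that a pair of vertices is in \emph{shell $r$} of $v$ if its nearer member is at distance exactly $r$ from $v$. Let
\[
\Inf_r=\sum_v\sum_e\Exp\big[(f_v(G)-f_v(G^e))^2;\ \text{$e$ is in shell $r$ of $v$}\big] \, .
\]
These numbers sum to at most $\Inf(f)$. So there is an $r$ with $1\le r\le\ln n/(10\ln(c+2))$ and $\Inf_{r+1}=o(n)$.

Let $G'$ be an independent copy of $G$. For a vertex set $A$, let $G_A$ agree with $G$ on the pairs that meet $A$, and with $G'$ on all other pairs. Define $g_v=f_v(G_{B_r(v)})$. The event $B_r(v)=A$ depends only on pairs that meet $A$. So $G_{B_r(v)}$ has the law of $G$, and $\Exp g_v=\Exp f_v(G)$. Similarly, conditioned on $uv$ being an edge, $G_A$ has the law of $G$ for $A=A_{uv}=B_r(u)\cup B_r(v)$.

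Condition on the pairs of $G$ that meet $B_r(v)$. For each neighbor $u$ of $v$, the graph $G_{A_{uv}}$ is then obtained from $G_{B_r(v)}$ by resampling a fixed set of pairs in shell $r+1$ of $v$. The Efron--Stein and Cauchy--Schwarz inequalities give
\[
\Exp\sum_v\sum_{u\sim v}\big|g_v-f_v(G_{A_{uv}})\big|\le\Big(\sum_v\Exp\deg(v)^2\Big)^{1/2}\,\Inf_{r+1}^{1/2}=o(n) \, .
\]
Hence $\Exp\,\val(g)=\Exp\,\val(f)+o(n)$. Fix $G'$ and the seed so that $\Exp\,\val(g)$ is at least its average.

Now $g_v$ is a function of the ball of radius $r+1$ around $v$, including the names of its vertices. Apply this function on the Poisson tree, with independent uniform names in $\{1,\ldots,n\}$, and output $0$ if two names in the ball collide. A ball of radius $r+2$ has expected size $O(n^{1/10})$. So the usual exploration couples the named ball of this radius around a random vertex of $G$ with the one in the tree, with probability $1-o(1)$. Since degrees have bounded second moment, the rounding described in the introduction gives a local independent set of density at least $\Exp\,\val(f)/n-o(1)$. This density is at most $\aloc(c)$.

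Finally, a polynomial map $p$ of degree $D$ has $\Inf(p)\le2D\,\Exp\|p\|^2$, and truncation does not increase influence.
\end{proofof}

\begin{proofof}{Corollary~\ref{cor:main}}
The first statement follows by dividing the estimate in Theorem~\ref{thm:main} by~\eqref{eq:frieze}. For the second, our proof gives an algorithm on the $d$-regular tree with density at least $(\ln d+\ln\ln d-8)/d$ and some finite radius $r$. Given a graph of maximum degree at most $d$ and girth more than $2r+3$, attach trees to make it $d$-regular and run this algorithm. The output is independent, and each original vertex joins it with the same probability as on the tree. So some choice of labels gives a set of the required size.
\end{proofof}

\end{document}
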